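\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem*{THM}{Main Theorem}
\newtheorem*{quest}{Question}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Lip}{\operatorname{Lip}_0}
\newcommand{\Id}{\operatorname{Id}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Squares and cubes of Lipschitz-free spaces]{A Lipschitz-free space can be isomorphic to its cube but not to its square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact geodesic metric space whose Lipschitz-free space is isomorphic to its cube but not to its square, and whose space of Lipschitz functions behaves in the same way. This solves in the negative the square problem, the infinite sum problem and the Schroeder--Bernstein problem for both classes of Banach spaces.
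\end{abstract}

\maketitle

\section{Introduction}

Given a metric space $M$ with base point $0$, we write $\Lip(M)$ for the Banach space of real Lipschitz functions on $M$ vanishing at $0$, normed by the Lipschitz constant. The evaluations $\delta_x$ span a predual $\F(M)$, the Lipschitz-free space over $M$. Every Lipschitz map from $M$ to a Banach space that vanishes at $0$ extends to an operator on $\F(M)$ with the same norm.

All Banach spaces in this paper are real, direct sums and powers $X^p$ carry the $\ell_1$ norm, and $\simeq$ stands for linear isomorphism. Powers of free spaces are again free spaces, because of the following construction.

\begin{defn}
The wedge $\bigvee_j M_j$ of a family of pointed metric spaces is obtained by identifying their base points. The distance between points of different pieces is the sum of their distances to $0$.
\end{defn}

Indeed, $\F(\bigvee_j M_j)$ is the $\ell_1$-sum of the spaces $\F(M_j)$.

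The model for much of the theory is $\F([0,1])=L_1$, and one would like to know which features of this example persist, and for which metric spaces. Consider the Daugavet property, that is, the identity $\norm{\Id+T}=1+\norm{T}$ for operators of rank one. Here the answer was completed by Avil\'es and Mart\'inez-Cervantes, who proved that the metric property $(Z)$ of \cite{IKW} characterizes length spaces.

\begin{thm}[\cite{AM}, \cite{GPR}, \cite{IKW}]\label{length}
For a complete metric space $M$, each of the following conditions implies the others:
\begin{enumerate}
\item $M$ is a length space;
\item the unit ball of $\F(M)$ has no strongly exposed point;
\item $\F(M)$ has the Daugavet property;
\item $\Lip(M)$ has the Daugavet property.
\end{enumerate}
\end{thm}

On the isomorphic side, the most useful feature of $L_1$ is that it is isomorphic to its own countable $\ell_1$-sum. The basic results in this direction are the following.

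\begin{thm}[\cite{CDW}, \cite{Kaufmann}]
If $M$ is infinite, then $\F(M)\simeq\F(M)\oplus\ell_1$. If $M$ is a Banach space, then $\F(M)$ is isomorphic to its countable $\ell_1$-sum.
\end{thm}

The second assertion was extended to many other metric spaces in \cite{AACD}. It is what allows the use of Pe{\l}czy\'nski's decomposition method, the usual way of proving that two free spaces are isomorphic. The following problems are open according to the recent survey \cite[Section 2]{Aliaga}, and so are their versions for $\Lip(M)$ and $\ell_\infty$-sums.

\begin{quest}
Is $\F(M)$ isomorphic to its countable $\ell_1$-sum, or at least to its square, for every infinite metric space $M$? Are two free spaces isomorphic whenever each is isomorphic to a complemented subspace of the other?
\end{quest}

We show that all the answers are negative, even for compact spaces satisfying the conditions of Theorem~\ref{length}. In fact, the sequence of powers of a free space can have any prescribed period.

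\begin{THM}
For every integer $r\geq0$ there is a compact geodesic metric space $M$ such that, for all integers $p,q\geq1$,
$$\F(M)^p\simeq\F(M)^q\iff \Lip(M)^p\simeq\Lip(M)^q\iff p-q\in r\mathbb Z.$$
When $r=0$, the algebras of operators on $\F(M)$ and on $\Lip(M)$ admit unital homomorphisms onto $\Real$. There are also countable compact metric spaces with the same properties.
\end{THM}

For $r=2$, the spaces $\F(M)$ and $\F(M\vee M)=\F(M)^2$ are complemented in each other without being isomorphic. For $r=0$, let $X$ be $\F(M)$ or $\Lip(M)$ and let $\chi$ be the homomorphism. Applying $\chi$ to the entries of operator matrices, we see that the identity of $X^{q+1}$ does not factor through $X^q$. Moreover, the operators on $X$ include neither a square root of $-\Id$ nor a unital copy of the algebra of $m\times m$ matrices with $m\geq2$. We collect these consequences.

\begin{thm}
The following statements hold, and they remain true with $\Lip$ in place of $\F$.
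\begin{enumerate}
\item There are compact geodesic spaces $M$ and $M'$ such that $\F(M)$ and $\F(M')$ are not isomorphic, although each is isomorphic to a complemented subspace of the other.
\item There is a compact geodesic space $M$ such that $\F(M)$ has no complex structure, is not isomorphic to $Y^m$ for any Banach space $Y$ and any $m\geq2$, and $\F(M)^{q+1}$ is never isomorphic to a complemented subspace of $\F(M)^q$.
\end{enumerate}
\end{thm}

Among general Banach spaces, the first one isomorphic to its cube but not to its square is due to Gowers \cite{Gowers}. Arbitrary periods were obtained by Gowers and Maurey \cite{GM} using $K$-theory. Our last step is also an index computation, but our spaces are of a different nature: in the countable case they are $\ell_1$-sums of finite-dimensional spaces. The plan of adding up finite-dimensional spaces, each one almost invisible from the others, goes back to Figiel \cite{Figiel}. Szarek \cite{Szarek} and Mankiewicz \cite{Mankiewicz} combined it with Gluskin's random spaces to exclude complex structures and to produce multiplicative functionals. The suggestion that generic metric spaces might answer the Question appears in \cite{Aliaga}.

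Our finite-dimensional pieces are free spaces of random graphs of large degree and girth. We prove that an operator between two of them multiplies most edges by approximately the same scalar, and that this scalar is approximately multiplicative. We also prove that operators of small rank on them factor through $\ell_1$, which makes different pieces independent. Finally, we tie $r$ graphs together and deform the result, in many bounded steps, into a space whose free space is isomorphic to some $\ell_1^n$ with constant $2$. Shifting along this deformation absorbs $r$ graphs at a time, and the index shows that the number of graphs modulo $r$ cannot change.

\section{Preliminaries}

This section contains the facts about factorization through $\ell_1$ and about random graphs that we need. The symbol $\avg$ denotes the average over a finite set.

\begin{defn}
For an operator $T\colon X\to Z$ with $Z$ finite-dimensional, $\gamma(T)$ is the infimum of $\norm{T_1}\norm{T_2}$ over all factorizations $T=T_2T_1$ through a space $\ell_1^s$ with $s$ finite.
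\end{defn}

This is a norm, and $\gamma(UTU')\leq\norm U\gamma(T)\norm{U'}$. Using an Auerbach basis of the range, we get $\gamma(T)\leq\operatorname{rank}(T)\norm T$. For each finite-dimensional $Z$ we fix an operator $\pi\colon\ell_1^s\to Z$ with $\norm\pi\leq2$ such that every $z\in Z$ has a preimage of norm at most $\norm z$.

\begin{lem}\label{gamma}
Let $Z$ and $Z_0$ be finite-dimensional.
\begin{enumerate}
\item If $X$ is the $\ell_1$-sum of spaces $X_j$, then $\gamma(T)\leq2\sup_j\gamma(T|_{X_j})$ for every $T\colon X\to Z$. If $X=L_1$, then $\gamma(T)\leq2\norm T$.
\item If $\gamma(T)\leq C\norm T$ for every $T\colon X\to Z$, then $\gamma(TU)\leq C\norm T\norm U$ for all $U\colon Z_0\to X^{**}$ and $T\colon X^{**}\to Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each $T|_{X_j}$ lifts through $\pi$ with norm at most $\gamma(T|_{X_j})+\varepsilon$, and these liftings define one on $X$. An operator $L_1\to Z$ is integration against a measurable function bounded by its norm, and we can lift this function measurably through $\pi$.

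(2) We apply the principle of local reflexivity in $X^*$ to $T^*(Z^*)\subset X^{***}$ and $U(Z_0)\subset X^{**}$. It gives $T_0\colon X\to Z$ with $\norm{T_0}\leq(1+\varepsilon)\norm T$ and $T_0^{**}U=TU$. Clearly $\gamma(T_0^{**})\leq\gamma(T_0)$.
\end{proof}

Graphs all of whose subgraphs are sparse can be approximated by random forests. This idea was used to embed them into $L_1$ in \cite{ALNRRV}; see also \cite{MN}. We need a version for liftings in which the sparsity depends on the scale.

\begin{lem}\label{lifting}
Let $G$ be a finite connected simple graph with edges of length one. Let $g\colon G\to Z$ be a $1$-Lipschitz map into a finite-dimensional space with $g(0)=0$, and let $\kappa\geq1$. Suppose that, for every integer $\ell\geq1$, every subset $A$ of $\{x:\norm{g(x)}\geq\kappa\ell\}$ spans at most $(1+1/\ell)|A|$ edges. Then the operator $T\colon\F(G)\to Z$ induced by $g$ satisfies $\gamma(T)\leq126\kappa$.
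\end{lem}

\begin{proof}
Put $w(x)=2+\norm{g(x)}$. We call a selector any partially defined map $\sigma$ that sends each vertex of its domain to one of its neighbours. It uses the edges that join $x$ to $\sigma(x)$.

We first associate a lifting of $g$ to each selector $\sigma$. Choose $\varphi(x)$ with $\pi\varphi(x)=g(x)$ and $\norm{\varphi(x)}\leq w(x)$. For $x$ in the domain of $\sigma$, choose $\psi(x)$ with $\pi\psi(x)=g(x)-g(\sigma(x))$ and $\norm{\psi(x)}\leq1$. Consider the equations
$$\Phi(x)=\frac2{w(x)}\varphi(x)+\Big(1-\frac2{w(x)}\Big)\big(\Phi(\sigma(x))+\psi(x)\big)$$
on the domain of $\sigma$, and $\Phi(x)=\varphi(x)$ elsewhere. The right-hand sides define a strict contraction, for the supremum norm, of the set of maps $\Phi$ with $\pi\Phi=g$. Let $\Phi_\sigma$ be its fixed point.

Let $C$ be the maximum of $\norm{\Phi_\sigma}/w$. If it is attained outside the domain of $\sigma$, then $C\leq1$. Otherwise, at a point where it is attained,
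$$Cw\leq2+(1-2/w)\big(C(w+1)+1\big)\leq3+Cw-C.$$
Hence $\norm{\Phi_\sigma}\leq3w$ in both cases. If $y=\sigma(x)$, it follows that
$$\norm{\Phi_\sigma(x)-\Phi_\sigma(y)}\leq\frac2{w(x)}\norm{\varphi(x)-\Phi_\sigma(y)}+1\leq12.$$

Now we choose $\sigma$ at random. Let $j\geq0$, $\ell=2^j$ and $V_j=\{\norm g\geq\kappa\ell\}$. By the hypothesis and Hall's theorem, $\ell$ copies of each edge spanned by $V_j$ can be assigned to its ends so that no vertex receives more than $\ell+1$ copies. This gives a bipartite multigraph between edges and vertices. By K\"onig's edge colouring theorem it splits into $\ell+1$ matchings, and each edge spanned by $V_j$ is matched in $\ell$ of them. Picking one matching uniformly, we obtain a random selector $\sigma_j$ that fails to use a given edge spanned by $V_j$ with probability at most $2^{-j}$.

Let $v$ be uniform in $[0,1)$ and independent of the $\sigma_j$. Let $\sigma$ agree with $\sigma_j$ on the band $\{\kappa2^{j+v}\leq\norm g<\kappa2^{j+1+v}\}$, and be undefined outside the bands. Take an edge $xy$ with $s=\norm{g(x)}\leq\norm{g(y)}$. If $s\geq2\kappa$, its ends lie in different bands with probability at most $\log_2(1+1/s)\leq2/s$. If both lie in the $j$-th band, then $2^{-j}\leq4\kappa/s$. So, for any value of $s$, the edge is unused with probability at most $\min\{1,6\kappa/s\}$. The expectation $\Phi$ of $\Phi_\sigma$ therefore satisfies
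$$\norm{\Phi(x)-\Phi(y)}\leq12+3(2s+5)\min\{1,6\kappa/s\}\leq63\kappa.$$
Since $g=\pi\circ(\Phi-\Phi(0))$, the lemma follows.
\end{proof}

In the next lemma, orientations are ignored when we speak of paths, cycles and distances.

\begin{lem}\label{graphs}
Let $r\geq0$, $R\geq1$ and $d\geq16(r+1)$ be integers. There is a simple graph $\Gamma$ on a finite set $V$, with $N=|V|$, whose edges are oriented and divided into classes $E_0,\dots,E_r$ with the following properties. Every vertex is the tail of $d$ edges and the head of $d$ edges of each class, and:
\begin{enumerate}
\item[(G1)] Every cycle of $\Gamma$ has more than $2R+2$ edges.
\item[(G2)] The operator $P_i$ of averaging over neighbours in $G_i=(V,E_i)$ has norm at most $d^{-1/4}$ on the mean zero functions in $\ell_2(V)$.
\item[(G3)] If $\ell\geq1$ is an integer, every $A\subset V$ with $|A|\leq Nd^{-8\ell}$ spans at most $(1+1/\ell)|A|$ edges of $\Gamma$.
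\item[(G4)] Let $\theta(x)\subset V$ consist of one or two points for each $x\in V$, and let $J$ be a set of edges. Suppose that for each $e'\in J$ there is an edge $xx'\notin J$ such that both ends of $e'$ are within distance $R$ of $\theta(x)\cup\theta(x')$ in $\Gamma\setminus J$. Then $|J|<3N$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $D=(r+1)d$ independent uniform permutations of $V$, $d$ for each class. For each of these permutations $\sigma$ and each $x\in V$, draw an edge with label $(\sigma,x)$ from $x$ to $\sigma(x)$. We let $N\to\infty$ with $r,R,d$ fixed, and we use two known facts about this model.

First, the numbers of cycles of lengths $1,2,\dots,2R+2$ converge jointly in law to independent Poisson variables \cite{DJPP}. So the probability that $\Gamma$ is simple and satisfies (G1) has a positive limit. Second, by Friedman's theorem \cite{Friedman}, with probability tending to one all eigenvalues of the adjacency matrix of $G_i$ except the first have absolute value at most $2\sqrt{2d-1}+1$. This gives (G2). It remains to show that (G3) and (G4) fail with probability tending to zero.

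For (G3), fix $\ell$ and $1\leq s\leq Nd^{-8\ell}$, and put $h=\lfloor s/\ell\rfloor+1$. The expected number of sets of size $s$ spanning at least $s+h$ edges is at most
$$\binom Ns\binom{Ds}{s+h}\Big(\frac sN\Big)^{s+h}\leq(\mathrm e^2D)^s\Big(\frac{\mathrm eDs}N\Big)^h\leq\Big(\frac{d^{4\ell}s}N\Big)^h\leq\Big(\frac sN\Big)^{h/2},$$
where we used $s<\ell h$ and $\mathrm e^2D\leq d^2$. We have $\ell\leq\log N$, and each pair $(\ell,h)$ comes from at most $\ell$ values of $s$. So (G3) fails with probability at most
$$(\log N)^2\sum_{h\geq1}\min\Big\{\frac14,\frac{h\log N}N\Big\}^{h/2}.$$
This tends to zero, as one sees by splitting the sum at $h=\sqrt N$.

If (G4) fails, then it fails with $|J|=3N$, because its hypothesis passes to subsets of $J$. There are at most $N^{2N}2^{DN}$ choices for $\theta$ and for the set of labels of $J$. Fix one, and condition on all the edges with other labels. This determines $\Gamma\setminus J$. It therefore determines a set of at most $cN$ ordered pairs of vertices, with $c=c(D,R)$, to which all edges of $J$ must belong. So at most $2^{DcN}$ completions of the permutations satisfy the hypothesis of (G4). If $h_\sigma$ labels of $J$ involve $\sigma$, there are $\prod_\sigma h_\sigma!\geq(3N)!\,D^{-3N}$ completions, all equally likely. Hence (G4) fails with probability at most
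$$N^{2N}\,2^{DN+DcN}D^{3N}/(3N)!,$$
which tends to zero because $(3N)!\geq N^{3N}$.
\end{proof}

We shall use (G2) through two standard consequences. If $t\geq1$ is an integer and $A,A'\subset V$ are at distance greater than $t$ in $G_i$, then $\langle1_A,P_i^t1_{A'}\rangle=0$, and so
\begin{equation}\label{mixing}
|A|\,|A'|\leq N^2d^{-t/2}.
\end{equation}
If $f\colon V\to\Real$ has median $m$, then
\begin{equation}\label{poincare}
\avg_{x\in V}|f(x)-m|\leq2\avg_{xx'\in E_i}|f(x)-f(x')|.
\end{equation}
Indeed, for the indicator of a set of density $\alpha\leq1/2$, the last average is at least $2(1-d^{-1/4})\alpha(1-\alpha)\geq\alpha/2$. The general case follows by integrating over level sets.

\section{The Main Theorem}

We fix $r\geq0$ and put $I=\{0,\dots,r\}$ and $K=(r+2)^{70}$. The constants implicit in the notation $O(\cdot)$ depend only on $r$. Most of the work is the construction of a finite-dimensional free space $H_k$ for each integer $k\geq1$.

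\begin{proof}[Proof of the Main Theorem.]
Fix $k$, put $R=K^{3k}$ and take an integer $d\geq\max\{R^6,(8k)^{k+1}\}$. Let $\Gamma$ be given by Lemma~\ref{graphs}.

For $S\subset I$ and integers $1\leq a\leq b\leq R$, the \emph{block} $W=W(S,a,b)$ is the weighted graph on $\{0\}\cup(V\times I)$ with the following edges:
\begin{itemize}
\item for each $i\in S$ and each $e\in E_i$ from $x$ to $x'$, a \emph{short edge} of length $1$ from $(x,i)$ to $(x',i)$, which we also call $e$;
\item for each $x\in V$ and $i<r$, a \emph{rung} of length $a$ from $(x,i)$ to $(x,i+1)$;
\item for each $(x,i)$, a \emph{leg} of length $b$ from $(x,i)$ to $0$.
\end{itemize}
We call $S$ the type of $W$, and we give $W$ its path metric. The short edges of a cycle that avoids $0$ form a nonempty closed trail in $\Gamma$. By (G1), such a cycle has more than $2R+2$ edges.

We regard each $\mu\in\F(W)$ as a signed measure on $V\times I$, with total variation $\norm\mu_1$. Nonzero distances are at least $1$, and all points are within distance $b$ of $0$. Thus
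\begin{equation}\label{tv}
\tfrac12\norm\mu_1\leq\norm\mu\leq b\norm\mu_1,\qquad\text{and hence}\qquad\gamma(\Id_{\F(W)})\leq2b.
\end{equation}

We use the usual description of $\F(W)$ as a quotient of the edge space; see for instance \cite{DKO}. Let $\mathcal E(W)$ be the $\ell_1$ space over the edges of $W$. Define $\partial\colon\mathcal E(W)\to\F(W)$ by sending an edge from $y$ to $y'$ to $\delta_y-\delta_{y'}$ divided by the length of the edge. Lipschitz constants can be computed along edges, so $\partial$ maps the unit ball onto the unit ball.

A \emph{lift} of $T\colon\F(W)\to\F(W')$ is an operator $\tilde T\colon\mathcal E(W)\to\mathcal E(W')$ with $\partial\tilde T=T\partial$. There is always one with $\|\tilde T\|\leq\norm T$. We write $\tilde T(e',e)$ for the coordinate of $\tilde Te$ at $e'$. Coordinates at edges that are absent from a block are taken to be zero.

Next we define test functions on $W(S,a,b)$. They are computed in the full block $W(I,a,b)$, whatever $S$ is. Let $\rho$ be the metric of the full block, and let $\rho_e$ be its path metric after the short edge $e$ is deleted. For an end $y$ of $e$, put
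$$h_y=\big(1-\rho(y,\cdot)/b\big)_+,\qquad h_{e,y}=\big(1-\rho_e(y,\cdot)/b\big)_+,\qquad\Delta(e,y)=\{h_{e,y}>0\}.$$
Both functions vanish at $0$. Since there are no short cycles avoiding $0$, the function $h_{e,y}$ vanishes at the other end of $e$. Its slope along every other edge is at most $1/b$. Therefore
\begin{equation}\label{tent}
\big|\langle h_{e,y},\partial c\rangle\mp c(e)\big|\leq\norm c/b\qquad\text{for all }c\in\mathcal E(W),
\end{equation}
with the upper sign if $y$ is the tail of $e$ and the lower sign if it is the head. We write $h_e$ for $h_{e,y}$ when $y$ is the tail.

Consider three blocks $W=W(S,a,b)$, $W'=W(S',a',b')$ and $W''=W(S'',a'',b'')$, and operators $T\colon\F(W)\to\F(W')$ and $U\colon\F(W')\to\F(W'')$. Using the test functions of $W'$, define
$$\lambda_i(T)=\avg_{e\in E_i}\langle h_e,T\partial e\rangle\ \text{ if }i\in S,\qquad\lambda_i(T)=0\ \text{ if }i\notin S.$$
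The functional $\lambda_i$ is linear, $|\lambda_i(T)|\leq\norm T$, and $\lambda_i(\Id_{\F(W)})=1$ for $i\in S$. By (\ref{tent}), every lift of $T$ satisfies
\begin{equation}\label{trace}
\Big|\lambda_i(T)-\avg_{e\in E_i}\tilde T(e,e)\Big|\leq\|\tilde T\|/b'\qquad(i\in S).
\end{equation}
The construction rests on the following five estimates.
\begin{align}
\gamma(T_0)&=O(\norm{T_0})&&\text{if }T_0\colon\F(W)\to Z,\ \dim Z\leq k,\label{smallrank}\\
\lambda_i(T)&=O(\gamma(T)/b'),\label{ideal}\\
\lambda_i(T)&=O(\norm T/b')&&\text{if }i\notin S',\label{absent}\\
\lambda_i(T)-\lambda_j(T)&=O(\norm T/b')&&\text{if }a=a'=1\text{ and }i,j\in S,\label{tied}
\end{align}
\begin{equation}\label{mult}
\lambda_i(UT)-\lambda_i(U)\lambda_i(T)=O\big(\norm U\norm T(1/b'+1/b'')\big).
\end{equation}

\medskip
Proof of (\ref{smallrank}): Assume $\norm{T_0}\leq1$, and let $f\colon W\to Z$ be the corresponding Lipschitz map. Fix $i\in S$. The coordinates of $f(\cdot,i)$ in an Auerbach basis of $Z$ are $1$-Lipschitz on $G_i$. By (\ref{mixing}) with $t=1$, each of them is within $1$ of its median outside a set of at most $4Nd^{-1/2}$ vertices. So at least $N/2$ vertices are mapped into a coordinate cube of side $2$. This cube is covered by at most $(2k)^k$ sets of diameter at most $1$. Hence there is $A_i\subset V$ with $|A_i|\geq N/d$ such that $f(A_i\times\{i\})$ has diameter at most $1$.

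By (\ref{mixing}) again, at most $Nd^{-9\ell}$ vertices are at distance greater than $20\ell$ from $A_i$ in $G_i$. In particular there is $x_0\in V$ within distance $20$ of $A_i$ in $G_i$ for all $i\in S$. Put $f_0(0)=0$ and $f_0(x,j)=f(x_0,j)$ for $(x,j)\in V\times I$. This map is $1$-Lipschitz and induces an operator of rank at most $r+1$. So it is enough to deal with the $1$-Lipschitz map $g=(f-f_0)/2$. By the choice of $x_0$,
$$\big|\{x\in V:\norm{g(x,i)}\geq21\ell\text{ for some }i\in S\}\big|\leq(r+1)Nd^{-9\ell}\leq Nd^{-8\ell}.$$

Subdivide the rungs and legs into edges of length one, and extend $g$ affinely along them. Once $0$ is removed, the rungs and legs over each $x\in V$ form a tree, and these trees are disjoint. Let $A$ be a set of vertices of the subdivided graph on which $\norm g\geq21\ell$, so that $0\notin A$. Let $A'\subset V$ be the set of ends in $\Gamma$ of the short edges spanned by $A$. By (G3), the number of these edges is at most $(1+1/\ell)|A'|$. As $A$ meets at least $|A'|$ of the trees, it spans at most $|A|-|A'|$ other edges. The total is at most $(1+1/\ell)|A|$, and Lemma~\ref{lifting} applies with $\kappa=21$.

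\medskip
Proof of (\ref{ideal}) and (\ref{absent}): We may assume $i\in S$. Let $T=T_2T_1$ be a factorization through $\ell_1^s$. Write $T_2=\partial T_3$ with $\norm{T_3}\leq\norm{T_2}$. Then $T_3T_1\partial$ is a lift of $T$ of norm at most $\norm{T_1}\norm{T_2}$ and rank at most $\dim\F(W)=(r+1)N$. The trace of its compression to $\ell_1(E_i)$ is bounded in absolute value by the product of these two numbers. Since $|E_i|=dN$ and $d\geq b'$, (\ref{ideal}) follows from (\ref{trace}). If $i\notin S'$, then $\tilde T(e,e)=0$ for all $e\in E_i$, so (\ref{absent}) also follows from (\ref{trace}).

\medskip
For the two remaining estimates we may assume $\norm T,\norm U\leq1$ and $i\in S$, and we fix lifts $\tilde T$ and $\tilde U$ of norm at most one. Apply (\ref{poincare}) to each coordinate of the map $x\mapsto T\delta_{(x,i)}$ and use (\ref{tv}). We find $m\in\F(W')$ such that the measures $\mu_x=T\delta_{(x,i)}-m$ satisfy
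\begin{equation}\label{mass}
\avg_{x\in V}\norm{\mu_x}_1=O(1).
\end{equation}
Put $u(x)=\langle h_{(x,i)},\mu_x\rangle$. We show that, for any $m$ satisfying (\ref{mass}),
\begin{equation}\label{diagonal}
\lambda_i(T)=\avg_{x\in V}u(x)+O(1/b'),\qquad\avg_{e\in E_i}|\tilde T(e,e)-\lambda_i(T)|=O(1/b').
\end{equation}
Let $e\in E_i$ have ends $y=(x,i)$ and $y'=(x',i)$, in either order. By (\ref{tent}), $\tilde T(e,e)$ is within $1/b'$ of $\langle h_{e,y},\mu_x-\mu_{x'}\rangle$. Also $0\leq h_y-h_{e,y}\leq1_{\Delta(e,y')}$, because a shortest path from $y$ that uses $e$ must begin with $e$. Hence
$$|\tilde T(e,e)-u(x)|\leq1/b'+|\mu_x|(\Delta(e,y'))+|\mu_{x'}|(\Delta(e,y)).$$
For fixed $y$, the sets $\Delta(e,y')$ corresponding to the different short edges $e=yy'$ are disjoint. Ot\-her\-wise there would be a cycle with at most $2R+2$ edges avoiding $0$. So the sum of the last two terms over $e\in E_i$ is at most $\sum_x\norm{\mu_x}_1=O(N)$.

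It follows that the averages over $E_i$ of $|\tilde T(e,e)-u(x)|$ are $O(1/b')$, whether $x$ is taken to be the tail or the head of $e$. Together with (\ref{trace}), this gives the first part of (\ref{diagonal}). It also gives $\avg_{xx'\in E_i}|u(x)-u(x')|=O(1/b')$. By (\ref{poincare}), $u$ is within $O(1/b')$ of a constant in mean, and the second part follows.

\medskip
Proof of (\ref{tied}): Put $\mu'_x=T\delta_{(x,j)}-m$, with the same $m$. Since $a=1$, we have $\norm{\mu_x-\mu'_x}\leq r$, so the measures $\mu'_x$ also satisfy (\ref{mass}). Since $a'=1$, we have $|h_{(x,i)}-h_{(x,j)}|\leq r/b'$. The function $h_{(x,j)}$ is $1/b'$-Lipschitz, so
$$\big|\langle h_{(x,i)},\mu_x\rangle-\langle h_{(x,j)},\mu'_x\rangle\big|\leq\frac r{b'}\big(\norm{\mu_x}_1+1\big).$$
Now we average over $x$ and apply the first part of (\ref{diagonal}) to $i$ and to $j$.

\medskip
Proof of (\ref{mult}): The product $\tilde U\tilde T$ is a lift of $UT$. It is enough to prove that
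\begin{equation}\label{off}
\sum_{e\in E_i}\ \sum_{e'\neq e}|\tilde U(e,e')|\,|\tilde T(e',e)|=O(dN/b'),
\end{equation}
where $e'$ ranges over the edges of $W'$. Indeed, (\ref{trace}), (\ref{off}) and (\ref{diagonal}) then give, up to errors $O(1/b'+1/b'')$,
$$\lambda_i(UT)\approx\avg_{e\in E_i}\tilde U(e,e)\tilde T(e,e)\approx\lambda_i(T)\avg_{e\in E_i}\tilde U(e,e)\approx\lambda_i(T)\lambda_i(U).$$
This includes the case $i\notin S'$, in which the last three terms vanish.

The columns of $\tilde U$ and $\tilde T$ have $\ell_1$ norm at most one. So a fixed $e$ contributes at most $1$ to (\ref{off}), and so does a fixed $e'$. Call $x\in V$ good if $\norm{\mu_x}_1\leq R$, and call $e\in E_i$ good if both its ends are good. We can discard three kinds of terms:
\begin{itemize}
\item those where $e$ is not good, which add up to $O(dN/R)$ by (\ref{mass});
\item those where $e'$ is a rung or a leg, which add up to $O(N)$;
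\item those where $e'$ is short and $|\tilde T(e',e)|<2/b'$, which add up to at most $2(r+1)dN/b'$.
\end{itemize}
The remaining terms add up to at most $|J_0|$, where $J_0$ is the set of short edges $e'$ such that $|\tilde T(e',e)|\geq2/b'$ for some good $e\neq e'$. Since $d\geq R^6$, it suffices to show that $|J_0|=O(R^5N)$.

For each $e'\in J_0$, fix such an edge $e=xx'$. By (\ref{tent}), each end $y$ of $e'$ satisfies
$$(|\mu_x|+|\mu_{x'}|)(\Delta(e',y))\geq|\langle h_{e',y},\mu_x-\mu_{x'}\rangle|\geq1/b'\geq1/R.$$
For every $x\in V$, sample two points of $V\times I$, all samples being independent. If $x$ is good, we use a probability distribution that dominates $|\mu_x|/R$; otherwise we use any distribution. Let $\theta(x)$ be the projection of these two points to $V$.

Let $y$ and $y'$ be the ends of $e'$. With probability at least $1/(2R^2)$, the first sample of $x$ or of $x'$ lies in $\Delta(e',y)$. Independently, and with the same bound, the second sample of $x$ or of $x'$ lies in $\Delta(e',y')$. So we can fix $\theta$ in such a way that both events occur for all $e'$ in a set $J_1\subset J_0$ with $|J_1|\geq|J_0|/(4R^4)$.

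For $e'\in J_1$, the two ends of $e'$ are joined to $\theta(x)\cup\theta(x')$ by paths in $\Gamma\setminus\{e'\}$ with at most $R$ edges each. Call $e$ and the edges of these two paths the witnesses of $e'$. There are at most $2R+1$ of them, and $e'$ is not among them. Mark each element of $J_1$ independently with probability $1/(4R+2)$, and let $J$ be the set of marked edges that have no marked witness. The expected size of $J$ is at least $|J_1|/(8R+4)$. But $J$ always satisfies the hypothesis of (G4), so $|J|<3N$. Thus $|J_0|\leq12R^4(8R+4)N$, as required.

\medskip
This completes the proof of the five estimates, and we can define $H_k$. For $0\leq t\leq6k$ put
$$(a_t,b_t)=\begin{cases}(1,K^t)&\text{if }t\leq3k,\\(K^{t-3k},R)&\text{if }t\geq3k,\end{cases}\qquad X_t=\bigoplus_{j\in I}\F\big(W(I\setminus\{j\},a_t,b_t)\big).$$
Let $Y=\F(W(I,R,R))$ and
$$H_k=Y\oplus\bigoplus_{t=0}^{6k}X_t^{(r+1)^{6k-t}}.$$
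We say that the blocks in $X_t$ have level $t$, and that the block of $Y$ has level $6k$.

\medskip
Claim 1: For some integer $s$, the spaces $H_k^{r+1}\oplus\ell_1^{(r+1)N}$ and $H_k\oplus\ell_1^s$ are at Banach--Mazur distance $O(1)$.

Proof of Claim 1: Deleting the rungs of $W(S,R,R)$ changes distances by a factor of at most $2$, and leaves the wedge of the $r+1$ layers. A layer without short edges has free space $\ell_1^N$. Each $i\in I$ belongs to exactly $r$ of the sets $I\setminus\{j\}$. Hence $Y^r\oplus\ell_1^{(r+1)N}$ is at distance $O(1)$ from $X_{6k}$. Moreover, $X_t$ is at distance at most $K$ from $X_{t-1}$, and by (\ref{tv}) $X_0$ is at distance at most $2$ from an $\ell_1$ space. The claim follows by making these replacements simultaneously in
$$H_k^{r+1}\oplus\ell_1^{(r+1)N}=Y\oplus\big(Y^r\oplus\ell_1^{(r+1)N}\big)\oplus\bigoplus_{t=1}^{6k}X_t^{(r+1)^{6k-(t-1)}}\oplus X_0^{(r+1)^{6k+1}}.$$

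\medskip
Claim 2: Let $p,q\geq1$, let $k$ be large enough in terms of $p,q,r$, and put $\Omega=(r+2)^{7k}$. Suppose that there are operators $A\colon H_k^p\to H_k^q$ and $B\colon H_k^q\to H_k^p$ with
$$\norm A,\ \norm B,\ \gamma(\Id-BA),\ \gamma(\Id-AB)\leq\Omega.$$
Then $p-q\in r\mathbb Z$.

Proof of Claim 2: For large $k$, each of $H_k^p$ and $H_k^q$ consists of at most $\Omega$ blocks. Put $\eta=K^{-k}=\Omega^{-10}$. The letter $s$ will denote blocks of $H_k^p$, and $u,v,w$ blocks of $H_k^q$. We write $T_{uv}$ for the component of an operator $T$ from $v$ to $u$. A block is called low, middle or high according as its level lies in $[0,k)$, $[k,3k)$ or $[3k,6k]$. Blocks that are not low have $1/b\leq\eta$, and middle blocks have $a=1$.

By (\ref{tv}) and (\ref{ideal}), the following holds for $t\in\{k,2k\}$:
\begin{itemize}
\item[($*$)] If $T$ maps a block into a block of level less than $t$, and $U$ maps the latter into a block of level at least $t+k$, then $\lambda_i(UT)=O(\eta\norm U\norm T)$.
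\end{itemize}

Let $P$ be the projection of $H_k^p$ onto its blocks of level at least $2k$, and put $Q=APB$. Let $n_i$ be the number of those blocks whose type contains $i$. Let $n_i'$ be the number of high blocks of $H_k^q$ whose type contains $i$. In the next formula $s$ ranges over the blocks of level at least $2k$. Using (\ref{mult}) twice, then ($*$), and then (\ref{ideal}), we get
\begin{align*}
\sum_{u\text{ not low}}\lambda_i(Q_{uu})&=\sum_s\sum_{u\text{ not low}}\lambda_i(B_{su}A_{us})+O(\Omega^4\eta)\\
&=\sum_s\lambda_i((BA)_{ss})+O(\Omega^4\eta)=n_i+O(\Omega^4\eta).
\end{align*}
On the other hand, $\Id-Q=(\Id-AB)+A(\Id-P)B$. So (\ref{ideal}) and ($*$) give
\begin{equation}\label{high}
\lambda_i((\Id-Q)_{vw})=O(\Omega^3\eta)\qquad\text{whenever }v\text{ is high}.
\end{equation}
Subtracting the high diagonal terms, we obtain
\begin{equation}\label{index}
\sum_{u\text{ middle}}\lambda_i(Q_{uu})=n_i-n_i'+O(\Omega^4\eta).
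\end{equation}

We now compute the left-hand side in another way. Since $Q^2-Q=AP(BA-\Id)PB$, we have $\gamma(Q^2-Q)\leq\Omega^3$. Thus, for middle blocks $u$ and $w$,
$$\lambda_i(Q_{uw})=\sum_v\lambda_i(Q_{uv}Q_{vw})+O(\Omega^3\eta).$$
Three kinds of terms in this sum are $O(\Omega^5\eta)$ each.
\begin{itemize}
\item Let $v$ be high. Then $\lambda_i(Q_{vw})=O(\Omega^3\eta)$ by (\ref{high}), and we apply (\ref{mult}).
\item Let $v$ be low. Then $Q_{uv}Q_{vw}=\sum_sA_{us}(B_{sv}Q_{vw})$, with $s$ of level at least $2k$. We have $\lambda_i(B_{sv}Q_{vw})=O(\Omega^3\eta)$ by ($*$), and we apply (\ref{mult}) at the block $s$.
\item Let $v$ be middle, of a type different from that of $w$. Both types have $r$ elements, so some $j$ belongs to the type of $w$ but not to that of $v$. Either $\lambda_i(Q_{vw})=0$ by definition, or $\lambda_i(Q_{vw})=O(\Omega^2\eta)$ by (\ref{absent}) for $j$ and (\ref{tied}). Again we apply (\ref{mult}).
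\end{itemize}

For $S\subset I$ with $|S|=r$ and $i\in S$, consider the real matrix $\Lambda_{S,i}=(\lambda_i(Q_{uw}))$, indexed by the middle blocks of $H_k^q$ of type $S$. Applying (\ref{mult}) to the remaining terms, we see that the entries of $\Lambda_{S,i}^2-\Lambda_{S,i}$ are $O(\Omega^6\eta)$. So every complex eigenvalue $z$ of $\Lambda_{S,i}$ satisfies $z^2-z=O(\Omega^7\eta)$, and is within $O(\Omega^7\eta)$ of $0$ or $1$. The trace of $\Lambda_{S,i}$ is therefore within $O(\Omega^8\eta)$ of an integer.

Now $\Omega^8\eta=\Omega^{-2}$ tends to zero as $k\to\infty$. By (\ref{tied}), for large $k$ this integer does not depend on $i\in S$, and we call it $\nu_S$. Then (\ref{index}) becomes an equality of integers,
$$n_i-n_i'=\sum_{S\ni i}\nu_S.$$
Each $S$ has $r$ elements, so summing over $i$ gives $\sum_in_i-\sum_in_i'\in r\mathbb Z$. The type of $Y$ has $r+1$ elements, and the types of all other blocks have $r$. Hence $\sum_in_i\in p+r\mathbb Z$ and $\sum_in_i'\in q+r\mathbb Z$. Claim 2 is proved.

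\medskip
We can now define the metric spaces. Put $k_1=1$ and $k_{n+1}=k_n+\dim H_{k_n}$. Let $M_n$ be the wedge of the blocks of $H_{k_n}$, rescaled to have diameter $2^{-n}$. The space $M^\circ=\bigvee_nM_n$ is countable and compact, and
$$\F(M^\circ)=\Big(\bigoplus_nH_{k_n}\Big)_{\ell_1}.$$
Let $M$ be obtained from $M^\circ$ by replacing every edge with a segment of the same length. This space is compact and geodesic.

Every $f\in\Lip(M)$ is the sum of a function that is affine on each segment and a function that vanishes on $M^\circ$. This decomposition is bounded and weak$^*$ continuous. Differentiation identifies the functions of the second kind with a countable $\ell_\infty$-sum of copies of $(L_1/\Real1)^*$. Since $L_1/\Real1\simeq L_1$, we get $\F(M)\simeq\F(M^\circ)\oplus L_1$. Let $X$ denote either $\F(M^\circ)$ or $\F(M^\circ)\oplus L_1$. It remains to prove the assertions of the theorem for $X$ and $X^*$.

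The space $X$ contains a complemented copy of $\ell_1$, so $X\simeq X\oplus\ell_1$. Claim 1 then gives $X^{r+1}\simeq X$. Hence $X^p\simeq X^q$ when $p-q\in r\mathbb Z$, and this implies $(X^*)^p\simeq(X^*)^q$.

For the converse, fix $n$ and write
$$X^{**}=H_{k_n}\oplus Z_n,\qquad Z_n=\Big(\bigoplus_{m<n}H_{k_m}\Big)\oplus L_n^{**},$$
where $L_n$ is the sum of the spaces $H_{k_m}$ with $m>n$, together with $L_1$ if it is present. The first summand of $Z_n$ has dimension less than $k_n$. For $m>n$ we have $k_m\geq\dim H_{k_n}$, so (\ref{smallrank}) applies to all operators from the blocks of $H_{k_m}$ to $H_{k_n}$. By Lemma~\ref{gamma},
\begin{equation}\label{rest}
\gamma(UT)=O(k_n\norm U\norm T)\qquad\text{for all }T\colon H_{k_n}\to Z_n,\ U\colon Z_n\to H_{k_n}.
\end{equation}

Suppose that $(X^*)^p\simeq(X^*)^q$. Then there is an isomorphism $\Theta\colon(X^{**})^p\to(X^{**})^q$. Let $A\colon H_{k_n}^p\to H_{k_n}^q$ and $B\colon H_{k_n}^q\to H_{k_n}^p$ be the compressions of $\Theta$ and $\Theta^{-1}$. Their norms are bounded independently of $n$. The operator $\Id-BA$ is the product of the component of $\Theta$ from $H_{k_n}^p$ to $Z_n^q$ and the component of $\Theta^{-1}$ from $Z_n^q$ to $H_{k_n}^p$. There is a symmetric expression for $\Id-AB$. By (\ref{rest}),
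$$\gamma(\Id-BA)+\gamma(\Id-AB)\leq Ck_n,$$
with $C$ independent of $n$. For large $n$ the hypotheses of Claim 2 are satisfied, and so $p-q\in r\mathbb Z$.

Finally, let $r=0$. Let $Y_n$ be the summand $Y$ of $H_{k_n}$. All other blocks now have neither short edges nor rungs, so their free spaces are isometric to $\ell_1$ spaces. For an operator $T$ on $X^{**}$, let $T_n$ be its compression to $Y_n$, and define
$$\chi(T)=\lim_{\mathcal U}\lambda_0(T_n),$$
where $\mathcal U$ is a fixed free ultrafilter on $\mathbb N$. This functional is linear and $\chi(\Id)=1$. By (\ref{rest}) we have $\gamma((UT)_n-U_nT_n)=O(k_n\norm U\norm T)$. The legs of the block of $Y_n$ have length $K^{3k_n}$, so (\ref{ideal}) and (\ref{mult}) give $\chi(UT)=\chi(U)\chi(T)$. The required homomorphisms are $T\mapsto\chi(T^{**})$ for operators on $X$ and $T\mapsto\chi(T^*)$ for operators on $X^*$.
\end{proof}

\end{document}
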